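\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\jb}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Allen-Cahn equation with logarithmically small noise]{The sharp interface limit for the stochastic Allen-Cahn equation with logarithmically small noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

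\begin{abstract}
We consider the Allen-Cahn equation in dimension $d\geq3$, forced by an additive noise which is white in time and is correlated in space only over the width $\eps$ of the transition layer. Let $\sigma$ be the noise strength in microscopic units. For $d\geq4$ we prove that the solution converges locally uniformly to motion by mean curvature if and only if $\sigma^2|\log\eps|\to0$. For $d=3$ we prove convergence when $\sigma|\log\eps|^2\to0$. The convergence holds for all times, beyond singularities of the flow. The proof uses no expansion in $\sigma$. Its approximate solutions are random, and are obtained by bending a flat solution together with its noise.
\bigskip

\noindent{\sc R\'esum\'e:} Nous consid\'erons l'\'equation d'Allen-Cahn en dimension $d\geq3$, avec un bruit additif d'intensit\'e $\sigma$ corr\'el\'e \`a l'\'echelle $\eps$ de l'interface. Pour $d\geq4$, la solution converge localement uniform\'ement vers le mouvement par courbure moyenne si et seulement si $\sigma^2|\log\eps|\to0$. Pour $d=3$, la condition $\sigma|\log\eps|^2\to0$ suffit.
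\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the limit $\eps\to0$ in the stochastic Allen-Cahn equation
\begin{equation}\label{main}
\partial_tu_\eps=\Delta u_\eps+\eps^{-2}f(u_\eps)+\sigma\,\eps^{d/2-1}\rho_\eps*\xi
\end{equation}
on the torus $\T^d=\R^d/\mathbb Z^d$, $d\geq3$. Here $\xi$ is a space-time white noise, $\rho_\eps=\eps^{-d}\rho(\cdot/\eps)$ is a radial mollifier, and $f$ is an odd bistable function such as $f(u)=u-u^3$.

The meaning of the scaling is seen in microscopic variables. The function $u(t,x)=u_\eps(\eps^2t,\eps x)$ solves
\begin{equation}\label{micro}
du=(\Delta u+f(u))\,dt+\sigma\,dW
\end{equation}
on a torus of side $1/\eps$, where $W$ is a cylindrical Wiener process convolved with $\rho$. So $\sigma^2$ plays the role of a temperature, and $1/\eps$ is the size of the domains measured in layer widths.

Equation \eqref{micro} is Model A of \cite{HH} with an ultraviolet cutoff. Its phase boundaries are expected to move by mean curvature, \cite{AC,KO,Sp}. We ask how small $\sigma=\sigma(\eps)$ must be for this law to hold.

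\subsection{Interfaces and noise}

For $\sigma=0$ the limit is classical. We refer to \cite{Ch} for smooth flows, and to \cite{ESS,BS} for all times.

In one dimension the interface is a point, which diffuses under space-time white noise. This was shown in \cite{F95} when the noise strength is a large power of $\eps$. Every positive power is covered in \cite{BBDP} by a coupling, and in \cite{XZZ} by a hierarchy of correctors whose length grows as the power decreases.

In higher dimensions, most results concern a noise which is smooth on the macroscopic scale. It is constant in space in \cite{F99,We} and of transport type in \cite{RW}. Recently, a short-time limit for a space-dependent additive noise was obtained in \cite{XZ}. Such a noise pushes the interface coherently, and it survives in the limit.

Less is known when the noise acts independently on each microscopic piece of the interface. In \cite{BBP} a large deviation upper bound is proved for $d\leq3$ and an intensity which is polynomially small in $\eps$. Mean curvature flow has been derived from particle systems in \cite{DOPT,KS,FT}, where again the fluctuations on the scale of the layer are smaller than a power of $\eps$. On cylinders of fixed cross-section, planar waves persist for exponentially long times, \cite{BH}. See \cite{F24} for fluctuations around a flat interface, and \cite{WZ} for a sharp interface equation with thermal noise.

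\subsection{Main results}

We prove (Theorem \ref{thm:main}) that $u_\eps$ converges to the level set flow provided that
\begin{equation}\label{cond}
\sigma\,|\log\eps|^2\to0\quad\text{if }d=3,\qquad\qquad
\sigma^2|\log\eps|\to0\quad\text{if }d\geq4.
\end{equation}
The second condition is necessary for locally uniform convergence in every dimension, so the result is optimal for $d\geq4$. To our knowledge, the limit in \eqref{main} was not known even for $\sigma=\eps^\alpha$ with small $\alpha>0$.

Our argument has some features in common with the method of Antonopoulou, Bl\"omker and Karali \cite{ABK} for the stochastic Cahn-Hilliard equation. They compare the solution with an approximation up to a stopping time. A linear stability estimate and a martingale inequality then show that this time is not reached. In their formal analysis they also remove the noise by a change of variables, as we do here. Their stability estimate is pathwise and their approximation is deterministic, which restricts $\sigma$ to a large power of $\eps$.

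In contrast, our approximation is a \emph{random} flat solution, composed with a map that is nearly an isometry close to the interface. Our stability estimate concerns \emph{conditional expectations}, and it decays almost like the heat kernel. Both come from one observation (Lemma \ref{lem:bend}): if the noise is deformed together with the solution, its law does not change and the error is a small multiple of the curvature.

Several tools are borrowed. Barriers which trade an additive error for a shift go back to \cite{FM}. Slowly varying symmetry transformations are familiar from arguments of Mermin-Wagner type, cf.\ \cite{Pf}. We use martingale concentration as in first passage percolation, \cite{Ke}. Iterating local comparisons to follow a curved interface is in the spirit of \cite{KS,BS,CMST}. The cancellation of the drift by reflection is also central to the one-dimensional works cited above.

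\subsection{Outline of the paper}

Section \ref{sec:formal} explains formally where \eqref{cond} comes from. It is not used in the proofs. Section \ref{sec:main} contains the assumptions and the main theorem, which is proved in Section \ref{sec:proof}.

\section{Formal asymptotics}\label{sec:formal}

We use microscopic variables. Let $q$ be the standing wave,
\begin{equation}\label{wave}
q''+f(q)=0,\qquad q(0)=0,\qquad q(\pm\infty)=\pm1.
\end{equation}

\subsection{Outer expansion}

Away from the interface, $u\mp1$ is to leading order a Gaussian field of size $\sigma$ with correlations of unit range. A macroscopic region contains a power of $1/\eps$ many unit cells. The largest deviation is thus of order $\sigma|\log\eps|^{1/2}$, and it has to vanish if the convergence is to be uniform.

\subsection{Inner expansion}

Near the interface write $u\approx q(\fd)$, where $\fd$ is the signed distance. Projecting the equation on $q'$ gives
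\[
\partial_t\fd=\Delta\fd+\sigma\,(\text{noise})+\sigma^2F_2+\sigma^3F_3+\cdots,
\]
where the $F_k$ are local functions of the fluctuations. The curvature $\Delta\fd$ is of order $\eps$. If $\sigma$ is only logarithmically small, then \emph{every} term of this series is larger than the curvature, so the series cannot be truncated.

For a flat interface $\{z=0\}$, however, the reflection $(u,z)\mapsto(-u,-z)$ forces the mean of the whole series to vanish. The height should then behave like the solution of a stochastic heat equation in dimension $d-1$. At time $t$ its variance is of order $\sigma^2\log t$ for $d=3$, and of order $\sigma^2$ for $d\geq4$.

Curvature needs a time of order $1/\eps$ to move the interface by one layer width. Over this time the fluctuations are much smaller than the width, if \eqref{cond} holds. This suggests comparing the solution with a bent flat solution, and restarting the comparison after each time of order $1/\eps$.

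\section{The sharp interface limit}\label{sec:main}

\begin{assumption}\label{ass:f}
The function $f$ is smooth and odd, positive on $(0,1)$ and negative on $(1,\infty)$, with $f'(1)<0$ and $\sup f'<\infty$. The function $\rho\not\equiv0$ is smooth, radial and supported in the unit ball.
\end{assumption}

Under this assumption \eqref{wave} has a unique solution. It is odd and approaches $\pm1$ exponentially fast, and $q'>0$, $|q''|\leq Cq'$.

\begin{assumption}\label{ass:IC}
Let $\varphi_0\in C(\T^d)$. The initial data $u_\eps(0)$ are deterministic and continuous, $|u_\eps(0)|\leq1$, and $u_\eps(0)\to\pm1$ locally uniformly in $\{\pm\varphi_0>0\}$.
\end{assumption}

Since the noise is smooth in space and $f'$ is bounded above, \eqref{main} has a unique global solution; see \eqref{rpde} below.

Let $\varphi\in C([0,\infty)\times\T^d)$ be the unique viscosity solution of
\begin{equation}\label{level}
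\partial_t\varphi=|\nabla\varphi|\operatorname{div}\big(\nabla\varphi/|\nabla\varphi|\big),\qquad\varphi(0)=\varphi_0.
\end{equation}
A continuous nondecreasing function of a solution is again a solution, \cite{ES,CGG}. We need the following characterization, see \cite{Il1}, \cite[Section 10]{Il2} and \cite{HW}.

\begin{theorem}[Ilmanen]\label{thm:ilm}
Let $\mathcal Z\subset[0,\infty)\times\T^d$ be closed, with time slices $\mathcal Z_t$ and $\mathcal Z_0\subset\{\varphi_0=0\}$. Suppose that for every smooth mean curvature flow $(\Sigma_t)_{t\in[t_0,t_1]}$ of closed embedded hypersurfaces, $\Sigma_{t_0}\cap\mathcal Z_{t_0}=\emptyset$ implies $\Sigma_t\cap\mathcal Z_t=\emptyset$ for all $t\in[t_0,t_1]$. Then $\mathcal Z\subset\{\varphi=0\}$.
\end{theorem}

\subsection{Statement of the Main Theorem}

\begin{theorem}[Main Theorem]\label{thm:main}
Let $d\geq3$, and let Assumptions \ref{ass:f} and \ref{ass:IC} hold.
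\begin{enumerate}
\item If $\sigma=\sigma(\eps)\geq0$ satisfies \eqref{cond}, then for every compact set $E\subset\{\varphi\neq0\}$ and every $b>0$,
\begin{equation}\label{conv}
\lim_{\eps\to0}\PP\Big(\sup_{E}|u_\eps-\operatorname{sign}\varphi|>b\Big)=0.
\end{equation}
\item Conversely, if $\varphi_0\not\equiv0$ and \eqref{conv} holds for all such $E$ and $b$, then $\sigma^2|\log\eps|\to0$.
\end{enumerate}
\end{theorem}

\begin{remark}
In microscopic terms, the curvature law holds for domains of any large size up to $\exp(o(\sigma^{-2}))$ if $d\geq4$, and up to $\exp(o(\sigma^{-1/2}))$ if $d=3$.
\end{remark}

\begin{remark}
We do not claim that \eqref{cond} is optimal for $d=3$. For $d=2$ the same proof, with $\eta=|\log\eps|^{-1}$ and $V=\eps^{-1/2}$ in \eqref{eta}, gives \eqref{conv} only under the condition $\sigma^2\eps^{-1/2}|\log\eps|^3\to0$. Convergence in $L^1$ at fixed $\sigma$, and the case of space-time white noise, are not treated here.
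\end{remark}

\begin{remark}
The oddness of $f$ is structural. For a balanced $f$ which is not odd, the one-dimensional results of \cite{BB} suggest a drift of order $\sigma^2$. This would dominate the curvature as soon as $\sigma^2\gg\eps$.
\end{remark}

\section{The proof of the Main Theorem}\label{sec:proof}

\subsection{Idea of the proof}

The proof of part (1) has five steps.
\begin{enumerate}
\item Cut off the equation for a flat interface, without changing it before a stopping time $T_\eps$.
\item Show that bending a flat solution and its noise creates only a small error.
\item Deduce that the mean effect of a local perturbation decays.
\item Use a martingale inequality and the reflection symmetry to show that $T_\eps$ is not reached.
\item Use bent flat solutions as barriers for curved interfaces.
\end{enumerate}

We assume \eqref{cond} until the last paragraph of the proof, and we take $\eps$ small. Put $n=d-1$, $\Lambda=|\log\eps|$ and $\jb{r}=(1+|r|^2)^{1/2}$. Set
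\[
\eta=\Lambda^{-1},\quad V=\Lambda\quad(d=3),\qquad\quad
\eta=\max\{\Lambda^{-1},(\sigma^2\Lambda)^{1/4}\},\quad V=1\quad(d\geq4).
\]
Then
\begin{equation}\label{eta}
\Lambda^{-1}\leq\eta\to0,\qquad (\sigma+\eps)^2V\Lambda\,\eta^{-2}\to0.
\end{equation}
An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(\eps^k)$ for every $k$. These bounds will be uniform in all auxiliary indices, so we may intersect polynomially many such events.

Fix $b_0\in(0,\frac14)$ and $\mu\in(0,1)$ such that
\[
f'(v)\leq-2\mu\qquad\text{whenever}\quad\big||v|-1\big|\leq2b_0.
\]
Fix $Z_1$ with $q(Z_1)\geq1-b_0/2$ and $\gamma>0$ with $\gamma^2+d\gamma\leq\mu/4$. Let $\omega(z)=\cosh(\gamma z)$.

\subsection{A random PDE for the solution}

Let $B$ be the space-time white noise which generates $W$, extended to negative times. Define
\begin{equation}\label{zeta}
\zeta=(\Xi,\Theta),\qquad
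\zeta(t,x)=\sigma\int_{t-1}^t\!\int\cK(t-t',x-x')\,B(dt',dx'),
\end{equation}
where $\cK(t,\cdot)=\big((1-t)\rho,\ (1-t)\Delta\rho+\rho\big)$. This kernel is radial and smooth in space. We have $d\Xi=\sigma\,dW-\sigma(W_t-W_{t-1})\,dt$. Hence $\bar u=u-\Xi$ is a classical solution of
\begin{equation}\label{rpde}
\cN_\zeta[\bar u]=0,\qquad\text{where}\quad
\cN_\zeta[w]:=\partial_tw-\Delta w-f(w+\Xi)-\Theta .
\end{equation}

On a unit space-time cube, the $C^{1/3}$-norms of $\zeta/\sigma$ and $\nabla\zeta/\sigma$ have Gaussian tails. By \eqref{eta}, for each fixed $c>0$ and any polynomial number of cubes, w.o.p.\ on each of them
\begin{equation}\label{gauss}
\|\zeta\|_{C^{1/3}}+\|\nabla\zeta\|_{C^{1/3}}\leq c\eta .
\end{equation}
On this event the constants $\pm(1+C\eta)$ are barriers for \eqref{rpde}. So for each fixed $T$, w.o.p.
\begin{equation}\label{global}
|\bar u|\leq1+C\eta\qquad\text{for }t\leq T\eps^{-2}.
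\end{equation}
We may therefore modify $f$ outside $[-2,2]$, keeping it odd, so that $f'$ and $f''$ are bounded.

\subsection{The flat problem}

Let $L=\lceil1/\eps\rceil$ and $\T_L^n=\R^n/L\mathbb Z^n$, and write $x=(y,z)\in\T^n_L\times\R$. Until the end of Section \ref{sec:flat}, $B$ denotes a white noise on $\R\times\T^n_L\times\R$, and $\zeta$ is given by \eqref{zeta}.

Let $\chi(z)$ be a smooth even cutoff with $|\chi'|\leq1$, equal to $1$ for $|z|\leq\Lambda^3$ and to $0$ for $|z|\geq2\Lambda^3$. Put
\[
\Psi(v)=M_0\operatorname{sign}(v)\,(|v|-\eta)_+,\qquad M_0=1+\sup|f'|.
\]
For $t\leq1/\eps$ we consider bounded solutions of
\begin{equation}\label{flat}
\cN_{\chi\zeta}[U]+\Psi\big(U-q(z)\big)=0.
\end{equation}
This equation has Lipschitz coefficients and satisfies the comparison principle. The function $\Psi$ is odd and nondecreasing, and the extra term vanishes as long as $|U-q|\leq\eta$.

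\begin{lemma}\label{lem:conf}
Assume $|\chi\zeta|+|\nabla(\chi\zeta)|\leq\eta$ on a time interval $[s,s']$. If $U$ solves \eqref{flat} and $\|U(s)-q\|_{C^{5/2}}\leq M\eta$, then $\|U(t)-q\|_{C^{5/2}}\leq C_M\eta$ on $[s,s']$.
\end{lemma}

\begin{proof}
The function $v=U-q$ solves $\partial_tv-\Delta v=h$, where
\[
h=f(q+v+\chi\Xi)-f(q)+\chi\Theta-\Psi(v).
\]
If $v=C\eta$ with $C>2M_0$, then $h\leq(2M_0-C)\eta<0$, and similarly for $v=-C\eta$. Thus $|v|\leq C_M\eta$ and $|h|\leq C_M\eta$. Heat kernel smoothing over unit time intervals gives $\|v\|_{C^1}\leq C_M\eta$, and hence $\|h\|_{C^{1/2}}\leq C_M\eta$. The Schauder estimate in the space variables finishes the proof.
\end{proof}

\subsection{Bending the solution and the noise}

Let $g(t,y)$ be a deterministic continuous function on $[-3,\eps^{-1}+3]\times\T_L^n$, smooth for $t\geq0$ and for $t\leq0$, such that
\begin{equation}\label{gsmall}
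|\partial_tg|\leq\tfrac12,\qquad|\nabla g|+|D^2g|+|\nabla\partial_tg|\leq\Lambda^{-3}.
\end{equation}
Define
\[
Z=z+g(t,y),\qquad\Phi_t(y,z)=(y-Z\nabla g(t,y),\,Z),
\]
and let $S=\{0\leq t\leq\eps^{-1},\ |Z|\leq\Lambda^2\}$. The errors will be measured by
\[
N(t,y)=\eps^{d+4}+\sup_{|t'-t|\leq2,\ |y'-y|\leq4}
\big(|\partial_tg|+|\nabla\partial_tg|+|D^2g|+|D^3g|+|\nabla g|^2\big)(t',y').
\]
It is essential that $g$ itself does not appear in $N$, and that $\nabla g$ appears only quadratically.

\begin{lemma}\label{lem:bend}
For each $M$ there is a constant $C_0$ with the following property. One can couple $B$ with a white noise $\hat B$, with associated field $\hat\zeta$, such that the following holds w.o.p., uniformly in $g$.

Let $U$ be any solution of \eqref{flat} with $\|U(t)-q\|_{C^2}\leq M\eta$, let $K$ be smooth, and put $\hat U=U\circ\Phi+K$. At every point of $S$ where $t>0$ and $0\leq K\leq b_0$,
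\begin{equation}\label{key}
\begin{split}
\cN_{\hat\zeta}[\hat U]+\Psi(U-q)\circ\Phi\ \geq\ &q'(Z)\Big[(\partial_t-\Delta)g-C_0|\nabla g|^2-C_0K\mathbf 1_{|Z|\leq Z_1}\Big]\\
&+\Big[(\partial_t-\Delta+2\mu)K-C_0\eta\jb{Z}N\Big].
\end{split}
\end{equation}
If $g=0$ for $t\leq0$, one can take $\hat B=B$ for $t\leq0$, with $\hat B|_{t>0}$ independent of this common past.
\end{lemma}

\begin{proof}
\emph{Geometry.} By \eqref{gsmall}, $\Phi_t$ is a diffeomorphism from $\{|Z|<\Lambda^2+4\}$ onto $\T_L^n\times(-\Lambda^2-4,\Lambda^2+4)$, and $D\Phi=I+o(1)$. More precisely,
\[
D\Phi=I+\Omega+O(\jb{Z}N),\qquad
\Omega=\begin{pmatrix}0&-\nabla g\\ \nabla g^{\mathsf T}&0\end{pmatrix}.
\]
The matrix $\Omega$ is antisymmetric and $|\Omega|^2\leq CN$. So $D\Phi$ differs from the rotation $e^\Omega$ by $O(\jb ZN)$. Writing $J=\det D\Phi$, we obtain
\begin{equation}\label{geom}
|D\Phi\,D\Phi^{\mathsf T}-I|+|J-1|+|\partial_t\Phi|+|\Delta\Phi|\leq C\jb{Z}N.
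\end{equation}
The bounds on the last two terms follow by direct differentiation.

\emph{The coupling.} For $\phi\in L^2$ supported in $\{|Z|<\Lambda^2+4\}$ put
\[
\hat B(\phi)=B\big((\phi J^{-1/2})\circ\Phi^{-1}\big),
\]
and use an independent white noise elsewhere. The map inside $B$ is an $L^2$-isometry which preserves the time variable, so $\hat B$ is a white noise. If $g=0$ for $t\leq0$, we set $\hat B=B$ on all of $\{t\leq0\}$ instead.

For $(t,x)\in S$, the difference $\zeta(t,\Phi_t(x))-\hat\zeta(t,x)$ equals
\[
\sigma\int_{t-1}^t\!\int\Big[\cK\big(t-t',\Phi_t(x)-\Phi_{t'}(x')\big)J_{t'}(x')^{1/2}-\cK(t-t',x-x')\Big]\hat B(dt',dx').
\]
The integrand vanishes unless $|x-x'|\leq3$. In that range
\[
\Phi_t(x)-\Phi_{t'}(x')=e^{\Omega(t',y)}(x-x')+O(\jb ZN).
\]
Since $\cK$ is radial, the integrand is $O(\jb ZN)$. The difference is therefore a centered Gaussian variable with standard deviation at most $C\sigma\jb ZN$.

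Take a union bound over a grid whose mesh is a high power of $\eps$. Between grid points use \eqref{gauss} and $N\geq\eps^{d+4}$. The neighborhoods in the definition of $N$ are larger than those just used, which allows for this interpolation. We find that w.o.p.
\begin{equation}\label{disc}
|\zeta\circ\Phi-\hat\zeta|\leq\eta\jb ZN\quad\text{and}\quad|\hat\zeta|\leq\eta\qquad\text{on }S.
\end{equation}

\emph{The inequality.} Write $U=q+v$. The term $q\circ\Phi=q(Z)$ is differentiated exactly, and $v\circ\Phi$ is estimated by the chain rule and \eqref{geom}. This gives
\[
(\partial_t-\Delta)(U\circ\Phi)=\big[(\partial_t-\Delta)U\big]\circ\Phi
+q'(Z)(\partial_t-\Delta)g-q''(Z)|\nabla g|^2+O(\eta\jb ZN).
\]
We have $\chi=1$ on $\Phi(S)$. So by \eqref{flat} and \eqref{disc}, the first term on the right is
\[
f(U\circ\Phi+\hat\Xi)+\hat\Theta-\Psi(U-q)\circ\Phi+O(\eta\jb ZN).
\]
Finally, if $0\leq K\leq b_0$, then
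\[
f(U\circ\Phi+\hat\Xi+K)-f(U\circ\Phi+\hat\Xi)\leq-2\mu K+Cq'(Z)K\mathbf 1_{|Z|\leq Z_1}.
\]
Indeed, for $|Z|>Z_1$ both arguments lie within $2b_0$ of the same well, and for $|Z|\leq Z_1$ the function $q'$ is bounded below. Together with $|q''|\leq Cq'$, this proves \eqref{key}.
\end{proof}

\subsection{Decay of a local perturbation}

Let $\psi_0(y)=\sum_{m\in\mathbb Z^n}e^{-\gamma\jb{y+Lm}}$. For a point $x_*=(y_*,z_*)$ define the bump
\[
\fb_{x_*}(y,z)=\psi_0(y-y_*)\,e^{-\gamma\jb{z-z_*}}.
\]
We write $U^w[B]$ for the solution of \eqref{flat} which starts from $w$ at a given time $s\in[0,1/\eps]$.

\begin{lemma}\label{lem:decay}
Fix $M$. There is a deterministic function $\Gamma\geq0$ such that, for all $r\in[0,1)$ and all $y$,
\begin{equation}\label{sumsq}
\sum_{j\in\mathbb N_0,\ r+j\leq1/\eps}\ \ \sum_{x_*}\Gamma(r+j,\,y-y_*,\,z_*)^2\leq CV.
\end{equation}
Here $x_*$ runs over the integer points of $\T_L^n\times[-3\Lambda^3,3\Lambda^3]$.

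Moreover, for each $s$ and $x_*$ there is a white noise $\hat B$, equal to $B$ up to time $s$ and afterwards independent of this past, such that w.o.p.
\begin{equation}\label{decay}
U^{w+\eps\fb_{x_*}}[\hat B](t,y,0)\leq U^w[B](t,y,0)+\eps\,\Gamma(t-s,y-y_*,z_*)
\end{equation}
simultaneously for all $t\in[s,1/\eps]$, all $y$, and all $w$ with $\|w-q\|_{C^{5/2}}\leq M\eta$.
\end{lemma}

\begin{proof}
By translation let $s=0$ and $y_*=0$.

\emph{Two weights.} Put $\psi=\psi_0+\eps^d$, so that $|D^k\psi|\leq C_k\psi$. Let $p_\theta$ be the heat kernel on $\R^n$. With constants $\theta_0\geq1$ and $C_3$ to be chosen, set
\[
\delta=C_3\eta,\qquad\beta=n\delta,\qquad\theta=\theta_0+(1+\delta)t,\qquad G=p_\theta*\psi,
\]
and
\[
H=4\Delta G+\frac{2n+1}{\theta}\,G=\int\Big(\frac1\theta+\frac{|r|^2}{\theta^2}\Big)p_\theta(r)\,\psi(y-r)\,dr .
\]
Placing the derivatives on $p_\theta$ or on $\psi$, and using the Cauchy-Schwarz inequality, we get
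\begin{equation}\label{GH}
\begin{gathered}
G/\theta\leq H\leq CG\leq C,\qquad|D^2G|+|D^3G|\leq CH,\qquad|\nabla G|^2\leq CGH,\\
|\nabla G|\leq CG,\qquad|\nabla H|+|\Delta H|\leq CH .
\end{gathered}
\end{equation}
Also $\partial_\theta G=\Delta G$ and $\partial_\theta H=\Delta H-(2n+1)G/\theta^2$. In particular, $G$ and $H$ vary by at most a constant factor over bounded distances in $(t,y)$.

We have $(\partial_t-\Delta)G=\delta\Delta G\geq\delta H/4-n\delta G/\theta$. Hence, once $\theta_0$ is fixed large enough,
\begin{equation}\label{super}
(\partial_t-\Delta)(\theta^\beta G)\geq\tfrac14\delta\,\theta^\beta H,\qquad
(\partial_t-\Delta)(\theta^\beta H)\geq-\mu\,\theta^\beta H.
\end{equation}

\emph{The barrier.} Let $m_*=e^{-\gamma|z_*|}+\eps$. Choose $\kappa=C\eps m_*$, with $C$ so large that $\kappa G(0,y)\omega(z)>\eps\fb_{x_*}(y,z)$. For $t\geq0$ define
\[
g=C_1\kappa(1-e^{-\mu t})\theta^\beta G,\qquad
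K=\kappa\big(e^{-\mu t}G+C_2\eta\,\theta^\beta H\big)\,\omega(z),
\]
and let $g=0$ for $t\leq0$. Since $\beta\to0$, we have $\kappa\theta^\beta\leq\eps^{3/4}$, and \eqref{gsmall} holds. From \eqref{GH}, $e^{-\mu t}\leq C/\theta$, $\kappa\geq\eps^2$ and $H\geq c\eps^{d+1}$ we obtain
\[
N\leq CC_1\kappa\theta^\beta H,\qquad|\nabla g|^2\leq\eps^{1/2}\kappa\theta^\beta H.
\]

Let $\hat B$ and $C_0$ be given by Lemma \ref{lem:bend}, applied with the constant $C_M$ of Lemma \ref{lem:conf}. Put $C'=C_0\,\omega(Z_1+1)$ and $C_1=3C'/\mu$. We check the two brackets in \eqref{key}.

By \eqref{super} and $\omega''=\gamma^2\omega$,
\[
(\partial_t-\Delta+2\mu)K\geq\tfrac\mu2K\geq\tfrac\mu2C_2\eta\,\kappa\theta^\beta H\omega(z).
\]
Since $\jb Z\leq C\omega(z)$, the second bracket is positive once $C_2$ is fixed large enough.

By \eqref{super} again, the first bracket is at least
\[
\kappa\Big[2C'e^{-\mu t}G+\Big(\tfrac14C_1C_3\eta(1-e^{-\mu t})-C'C_2\eta-C_0\eps^{1/2}\Big)\theta^\beta H\Big].
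\]
For $t\geq1$ this is nonnegative if $C_3$ is fixed large enough. For $t\leq1$ it is nonnegative because $\theta^\beta H\leq CG$ and $\eta\to0$.

\emph{Comparison.} Write $U=U^w[B]$, $U'=U^{w+\eps\fb_{x_*}}[\hat B]$ and $\hat U=U\circ\Phi+K$. We work on the event where \eqref{disc} holds and both noises satisfy the hypothesis of Lemma \ref{lem:conf}. This event does not depend on $w$.

At $t=0$ we have $U'<\hat U$. Suppose that $U'=\hat U$ for the first time at some point of $S$. By Lemma \ref{lem:conf}, at this point $K=U'-U\circ\Phi\leq C\eta\leq b_0$. The point is thus not on $\{|Z|=\Lambda^2\}$, where $K\geq\eps^{C}\omega(\Lambda^2-1)>1$.

So it is an interior point, and there
\[
\cN_{\hat\zeta}[\hat U]\leq\cN_{\hat\zeta}[U']=-\Psi(\hat U-q(z))\leq-\Psi(U-q)\circ\Phi .
\]
The last step holds since $\hat U-q(z)\geq(U-q)\circ\Phi$, because $g\geq0$, $K\geq0$ and $q$ is increasing. This contradicts \eqref{key}. Hence $U'<\hat U$ on $S$.

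At $z=0$ the map $\Phi$ moves points by at most $Cg$, and $K\leq C\kappa\theta^\beta G$. So \eqref{decay} holds with $\Gamma=Cm_*\theta^\beta G$.

It remains to sum. We have $\sum_{z_*}m_*^2\leq C$. Since $\theta\leq L^2$,
\[
\sum_{y_*}G(t,y-y_*)^2\leq C\|G(t)\|^2_{L^2(\T_L^n)}\leq C\theta^{-n/2}.
\]
The left side of \eqref{sumsq} is therefore at most $C\sum_{1\leq j\leq2/\eps}j^{2\beta-n/2}$. This is bounded if $n\geq3$. If $n=2$, then $\beta=O(1/\Lambda)$ and the sum is $O(\Lambda)$.
\end{proof}

\subsection{Uniform bound for the flat interface}\label{sec:flat}

Let $U$ solve \eqref{flat} with $U(0)=q$, and define the stopping time
\[
T_\eps=\inf\big\{t\geq0:\ \|U(t)-q\|_{L^\infty}>\eta\big\}\wedge\eps^{-1}.
\]

\begin{prop}\label{prop:flat}
W.o.p.\ $T_\eps=\eps^{-1}$. Consequently, w.o.p.\ $\Psi(U-q)=0$ and $\|U(t)-q\|_{C^2}\leq C\eta$ for all $t\leq\eps^{-1}$.
\end{prop}

\begin{proof}
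Fix $t\leq1/\eps$ and $x_0=(y_0,0)$. Let $F=[U(t,x_0)]$, where $[\,\cdot\,]$ denotes truncation to $[-1,1]$. The function $-U(t,y,-z)$ solves the same problem with the white noise $-B(t,y,-z)$. Hence
\begin{equation}\label{mean}
\E F=0.
\end{equation}

\emph{Step 1: resampling one cube.} The variable $F$ depends on the noise in polynomially many cubes $Q_i=[s_i,s_i+1]\times(x_i+[0,1]^d)$ with integer corners, where $s_i\geq-1$ and $|z_i|\leq3\Lambda^3$. Order them so that $s_i$ is nondecreasing. Let $\cF_i$ be generated by the noise in the first $i$ cubes.

Replace $B|_{Q_i}$ by an independent copy $B_i'$, and denote the results by $U^{(i)}$ and $F^{(i)}$. Let $\sigma X_i$ and $\sigma X'_i$ be the suprema of the contributions of $B|_{Q_i}$ and $B_i'$ to $|\zeta|$. The variables $X_i$ and $X_i'$ have Gaussian tails and are independent of $\cF_{i-1}$.

These contributions vanish after the time $s=s_i+2$, and also outside a bounded neighborhood of $x_i$. Gronwall's inequality over a time interval of length at most two gives
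\begin{equation}\label{gron}
|U-U^{(i)}|\leq C\sigma(X_i+X_i')\,\fb_{x_i}\qquad\text{up to time }s.
\end{equation}
Let $\cH_i$ be generated by $B_i'$ and by the noise $B$ up to time $s$. We claim that
\begin{equation}\label{infl}
\big|\E[F-F^{(i)}\mid\cH_i]\big|\leq Cc_i(\sigma X_i+\sigma X'_i+\eps)+R_i,
\end{equation}
where the $c_i$ are deterministic, $\sum_ic_i^2\leq CV$, and $\E R_i=O(\eps^k)$ for all $k$.

If $s\geq t$, this follows from \eqref{gron} with $c_i=\fb_{x_i}(x_0)$ and $R_i=0$. If $s<t$, take $c_i=\Gamma(t-s,y_0-y_i,z_i)$. The bound on $\sum c_i^2$ then follows from \eqref{sumsq}. Put
\[
\cG(w)=\E\big[\,[U^w[B](t,x_0)]\ \big|\ B\text{ up to time }s\big].
\]
By the comparison principle $\cG$ is nondecreasing. After time $s$ the field $\zeta$ does not depend on $B|_{Q_i}$, so
\[
\E[F\mid\cH_i]=\cG(U(s)),\qquad\E[F^{(i)}\mid\cH_i]=\cG(U^{(i)}(s)).
\]
Now take conditional expectations in \eqref{decay}. Given the past, $\hat B$ and $B$ have the same law. So for all $w$ with $\|w-q\|_{C^{5/2}}\leq M\eta$,
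\begin{equation}\label{onestep}
\cG(w+\eps\fb_{x_i})\leq\cG(w)+\eps c_i+2\pi_i ,
\end{equation}
where $\pi_i$ is the conditional probability of the exceptional event in Lemma \ref{lem:decay}.

On an $\cH_i$-measurable event of overwhelming probability, $\sigma(X_i+X_i')\leq\eta$, and both $U(s)$ and $U^{(i)}(s)$ lie within $C\eta$ of $q$ in $C^{5/2}$. On this event we apply \eqref{onestep} successively $\lceil C\sigma(X_i+X'_i)/\eps\rceil$ times, starting from either state. All intermediate states are admissible if $M$ is a large enough constant. By \eqref{gron} and monotonicity we obtain \eqref{infl}, where $R_i$ is $C\pi_i/\eps$ plus twice the indicator of the complementary event.

\emph{Step 2: concentration.} By \eqref{mean}, $F=\sum_iD_i$ with the martingale differences
\[
D_i=\E[F\mid\cF_i]-\E[F\mid\cF_{i-1}]=\E[F-F^{(i)}\mid\cF_i].
\]
Since $\cF_i\subset\cH_i$, \eqref{infl} gives $|D_i|\leq Y_i+\E[R_i\mid\cF_i]$, where $Y_i=Cc_i(\sigma+\eps)(1+X_i)$.

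Let $D_i'$ be the truncation of $D_i$ to $[-Y_i,Y_i]$, and put $D_i''=D_i'-\E[D'_i\mid\cF_{i-1}]$. Then $\E|D_i-D_i''|\leq2\E R_i$. As $X_i$ is independent of $\cF_{i-1}$ and has Gaussian tails,
\[
\E\big[e^{\lambda D_i''}\mid\cF_{i-1}\big]\leq\exp\big(C\lambda^2c_i^2(\sigma+\eps)^2\big),\qquad\lambda\in\R.
\]
Thus, for each fixed $c\in(0,1)$ and every $k$,
\[
\PP(|F|>c\eta)\leq2\exp\Big(-\frac{c^2\eta^2}{C(\sigma+\eps)^2V}\Big)+O(\eps^k).
\]
By \eqref{eta}, $|F|\leq c\eta$ w.o.p. By Lemma \ref{lem:conf}, w.o.p.\ $U$ is Lipschitz in $(t,y)$ with a bounded constant. A union bound over a grid of mesh $\eps$ then shows that w.o.p.
\begin{equation}\label{plane}
|U(t,y,0)|\leq2c\eta\qquad\text{for all }t\leq\eps^{-1}\text{ and all }y.
\end{equation}

\emph{Step 3: from the plane to the whole space.} For $z\geq0$ let
\[
h(z)=q'(z)\Big(1+\int_0^z\frac{1-q(r)}{q'(r)^2}\,dr\Big).
\]
Then $h''+f'(q)h=-1$. By the exponential asymptotics of $q$, the function $h$ lies between two positive constants.

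On the event of \eqref{gauss} and \eqref{plane}, the function $v=U-q$ satisfies $v(0)=0$ and
\[
\big|\partial_tv-\Delta v-\alpha v+\Psi(v)\big|\leq Cc\eta,\qquad\alpha=f'(q)+O(\eta),
\]
where Lemma \ref{lem:conf} was used for the bound on $\alpha$. Since $-h''-\alpha h\geq\frac12$, the functions $\pm C'c\eta\,h$ are barriers in $\{z>0\}$ for a constant $C'$ independent of $c$. The same argument applies in $\{z<0\}$. So $|v|\leq Cc\eta$ everywhere, and this is at most $\eta/2$ if $c$ is small.
\end{proof}

\subsection{Curved interfaces}

We return to the solution $\bar u$ of \eqref{rpde} on the torus of side $1/\eps$.

\begin{prop}\label{prop:curved}
Let $D$ be smooth on $[t_0,t_1]\times\T^d$, with $|\nabla D|=1$ near $\{D=0\}$ and
\[
\partial_tD-\Delta D\geq\gamma_0\qquad\text{on }\{D=0\}
\]
for some $\gamma_0\in(0,1]$. Put $\fd(t,x)=\eps^{-1}D(\eps^2t,\eps x)$. For every sufficiently small $b>0$ the following implication holds w.o.p. If $\bar u\leq q(\fd)+b$ at time $t_0\eps^{-2}$, then $\bar u\leq q(\fd+1)+3b$ on $[t_0\eps^{-2},t_1\eps^{-2}]$.
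\end{prop}

\begin{proof}
We divide time into steps of length $\tau=a/\eps$. Here $a\in(0,1)$ is a small constant, and $b$ will be much smaller than $a$. There are polynomially many steps, so it is enough to treat one of them, which we shift to $[0,\tau]$. We show that w.o.p.\ the bound $\bar u\leq q(\fd)+b$ at time $0$ implies the same bound at time $\tau$, as well as
\begin{equation}\label{apriori}
\bar u\leq q(\fd+a)+3b
\end{equation}
on $[0,\tau]$. For a shorter last step only \eqref{apriori} is needed. Let $t^*\leq\tau$ be the largest time up to which \eqref{apriori} holds.

\emph{Step 1: a local barrier.} Let $x_0$ be a point with $\fd(0,x_0)=0$. Use coordinates $(y,z)$ centered at $x_0$, with the $z$-axis along $\nabla\fd$, and put $\ell=\eps^{-3/5}$. Let $A$ be the tangential Hessian of $D$ at the corresponding macroscopic point, and let $v_0$ be the value of $\partial_tD$ there. Since $D^2D\,\nabla D=0$, we have $v_0\geq\operatorname{tr}A+\gamma_0$. By Taylor's formula, for $|x|\leq2\ell$ and $t\leq\tau$,
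\[
\fd=z+g_0+O(\eps^{1/5}),\qquad g_0=\tfrac\eps2\,y\cdot Ay+\eps v_0t .
\]
Define $g=g_0+g_1$, where
\[
g_1=\eps(a+C_4\eps t)|y|^2-\tfrac12\gamma_0\eps t+C_5b(1-e^{-\mu t}).
\]
Cut $g$ off smoothly between $|y|=2\ell$ and $|y|=3\ell$, and regard it as a function on $\T_L^n$. For small $b$ it satisfies \eqref{gsmall}. For $|y|\leq\ell$,
\[
N\leq C\big(e^{-\mu t}+E(y)\big),\qquad E(y):=\eps+\eps^2|y|^2.
\]

Consider the window
\[
S'=\{0\leq t\leq t^*,\ |y|\leq\ell,\ |Z|\leq\Lambda^2\}.
\]
It lies in $\{|x|\leq2\ell\}$, and on it $Z=\fd+g_1+o(1)$. In the rotated coordinates, the noise of \eqref{micro} restricted to $\{|x|\leq3\ell\}$ is a white noise, and \eqref{zeta} keeps its form because $\cK$ is radial. After enlarging the probability space, we can therefore identify this noise with the restriction of $\hat B$ from Lemma \ref{lem:bend}.

Let $U$ be the corresponding flat solution from Proposition \ref{prop:flat}, so that $\Psi(U-q)=0$. Put $\hat U=U\circ\Phi+K$, where
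\[
K=2be^{-\mu t}+\eta^{1/2}\big(e^{-\mu t}+E(y)\big)\omega(Z)+e^{\gamma(\jb y-\ell)}.
\]

The operator $\partial_t-\Delta+2\mu$ is nonnegative on the first and third terms of $K$. On the second term it gives at least $\mu/2$ times that term. This follows from the choice of $\gamma$, from \eqref{gsmall}, and from $|\nabla E|+|\Delta E|=o(E)$. Since $\eta^{1/2}\gg\eta$, the second bracket in \eqref{key} is positive on $S'$.

For the first bracket choose
\[
C_4=C_0\big(\sup|D^2D|+1\big)^2+1,\qquad C_5=3C_0/\mu,
\]
and then $a$ so small that $2na(1+C_4)\leq\gamma_0/4$. On $S'$ we get
\[
(\partial_t-\Delta)g-C_0|\nabla g|^2\geq\tfrac14\gamma_0E(y)+3C_0be^{-\mu t}.
\]
For $|Z|\leq Z_1$ and $|y|\leq\ell/2$, the right side exceeds $C_0K$. So the first bracket is nonnegative on $S'$, except possibly where $|Z|\leq Z_1$ and $|y|>\ell/2$.

At time $0$ we have $\hat U\geq q(\fd-o(1))+2b>\bar u$. Suppose that $\bar u=\hat U$ for the first time at a point of $S'$. Since $g_1\geq-a/2$, the bound \eqref{apriori} gives at this point
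\[
K=\bar u-U\circ\Phi\leq q(\fd+a)-q(\fd-a)+4b\leq b_0,
\]
provided $a$ and $b$ are small. This excludes $|y|=\ell$ and $|Z|=\Lambda^2$, where $K\geq1$.

The exceptional set $\{|Z|\leq Z_1,\ |y|>\ell/2\}$ is excluded too. There $g_1\to\infty$ and thus $\fd\to-\infty$, so that for small $b$
\[
\bar u\leq-1+4b<q(-Z_1)-C\eta\leq\hat U.
\]
At any other point, touching gives $\cN_{\hat\zeta}[\hat U]\leq0$, which contradicts \eqref{key}. Hence $\bar u<\hat U$ on $S'$.

\emph{Step 2: covering the torus.} We apply Step 1 at all points of a $1$-net of $\{\fd(0,\cdot)=0\}$, of polynomial cardinality. Require $C_5b\leq\gamma_0a/4$, and choose $Z_2$ with $q(Z_2-1)\geq1-b/4$.

Since $|\partial_t\fd|\leq C\eps$, a point with $|\fd|\leq Z_2$ is at bounded distance from a point of the net. In the corresponding window $K=2be^{-\mu t}+o(1)$ at this point. So for $t\leq t^*$,
\begin{equation}\label{near}
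\bar u\leq q\big(\fd+\tfrac14\gamma_0a-\tfrac12\gamma_0\eps t\big)+2be^{-\mu t}+o(1)\qquad\text{on }\{|\fd|\leq Z_2\}.
\end{equation}
On $\{\fd\geq Z_2\}$, \eqref{global} gives $\bar u\leq q(\fd)+b/2$.

On $\{\fd\leq-Z_2\}$ we compare with $-1+b/2+2be^{-\mu t}$. This function is a supersolution of \eqref{rpde} by \eqref{gauss}. It dominates $\bar u$ at time $0$, and also on $\{\fd=-Z_2\}$ by \eqref{near}. So it dominates $\bar u$ in this region up to time $t^*$.

These three bounds improve \eqref{apriori} strictly, and hence $t^*=\tau$. At time $\tau$ the shift in \eqref{near} is negative and $e^{-\mu\tau}=o(1)$. They therefore give $\bar u\leq q(\fd)+b$ at time $\tau$.
\end{proof}

\subsection{Final step}

We now use macroscopic variables. Let $\mathcal O$ be the set of points of $[0,\infty)\times\T^d$ which have a relative neighborhood $O$ such that
\[
\PP\Big(\sup_Ou_\eps>-1+b\Big)\to0\qquad\text{for every }b>0.
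\]
The set $\mathcal O$ is deterministic and open, and this convergence holds on each of its compact subsets.

Let $D$ be as in Proposition \ref{prop:curved}. Suppose that $u_\eps(t_0)\leq-1+o(1)$ in probability, uniformly on a neighborhood of $\{D(t_0,\cdot)\leq0\}$. By \eqref{gauss} and \eqref{global}, the hypothesis of the proposition then holds for each small $b$ with probability tending to one. It follows that
\begin{equation}\label{incl}
\{(t,x):\ t_0<t<t_1,\ D(t,x)<0\}\subset\mathcal O.
\end{equation}
If $t_0=0$, the time $t=0$ can be included.

First let $\varphi_0(x_0)<0$. Take $D=|x-x_0|-(r_0-Ct)$ with $r_0$ small and $C>2n/r_0$, on a short time interval. Here and below, $D$ is smoothed away from its zero set without changing its sign. By Assumption \ref{ass:IC} and \eqref{incl}, $(0,x_0)\in\mathcal O$.

Next let $(\Sigma_t)_{t\in[t_0,t_1]}$ be a smooth mean curvature flow of closed hypersurfaces with $\{t_0\}\times\Sigma_{t_0}\subset\mathcal O$. Extend it slightly beyond $t_1$. The distance function $d_\Sigma$ to $\Sigma_t$ is smooth where it is small and positive, and there $|\partial_td_\Sigma-\Delta d_\Sigma|\leq C'd_\Sigma$. Thus
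\[
D=d_\Sigma-r_0e^{-(C'+1)(t-t_0)}
\]
satisfies the conditions of Proposition \ref{prop:curved} for small $r_0$. By \eqref{incl}, $\{t\}\times\Sigma_t\subset\mathcal O$ for all $t\in[t_0,t_1]$.

The complement $\mathcal Z$ of $\mathcal O$ therefore avoids smooth flows, and $\mathcal Z_0\subset\{\varphi_0\geq0\}$. Theorem \ref{thm:ilm}, applied to the solution $\min(\varphi,0)$ of the equation in \eqref{level}, shows that $\{\varphi<0\}\subset\mathcal O$. Together with \eqref{global} and \eqref{gauss}, this proves \eqref{conv} on $\{\varphi<0\}$. Replacing $(u_\eps,\xi,\varphi)$ by $(-u_\eps,-\xi,-\varphi)$ proves it on $\{\varphi>0\}$. This is part (1).

For part (2) we drop \eqref{cond}. Suppose, say, that $u_\eps\to1$ in probability, uniformly on a cylinder $E=I\times\overline{B_r(x_0)}$. Fix $\phi\in C_c^\infty(\R^d)$ with $\rho*\phi\not\equiv0$. Consider the variables
\[
\xi_j=\int\big(W_{j+1}-W_j\big)(x)\,\phi(x-x_0/\eps)\,dx,\qquad[j,j+1]\subset\eps^{-2}I,\quad j\in\mathbb N.
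\]
They are independent centered Gaussians with a fixed positive variance, and their number is of order $\eps^{-2}$. Hence $\max_j|\xi_j|\geq c\Lambda^{1/2}$ with probability tending to one.

On the other hand, test \eqref{micro} with $\phi(\cdot-x_0/\eps)$ over $[j,j+1]$ and use $f(1)=0$. This gives
\[
\sigma\max_j|\xi_j|\leq C\sup_E|u_\eps-1|
\]
whenever the supremum is at most $1$. Therefore $\sigma\Lambda^{1/2}\to0$, and Theorem \ref{thm:main} is proved. \qed

\end{document}
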